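\documentclass[10pt,leqno,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\Re}{\operatorname{Re}}

\title[Prandtl equations with secondary flow]{Prandtl equations with secondary flow:\\ generic non-existence of solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $3D$ Prandtl equations and show that for generic smooth initial data they have no solution of class $C^3$, on any time interval and for any outer flow. We also obtain generic non-existence for the steady $3D$ equations, in an open set of inflow data which accumulates at the Blasius profile, and for the $2D$ equations near a non-degenerate critical point.
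\end{abstract}

\maketitle

\section{Introduction}
The Prandtl equations describe the thin layer that a fluid of small viscosity forms along a wall. Writing $\bu=(u,v)$ for the tangential velocity and $w$ for the normal one, they read
\begin{align}\label{eq:P}
\left\{
\begin{aligned}
\partial_t\bu+\bu\cdot\nabla_H\bu+w\partial_z\bu-\partial_{zz}\bu+\nabla_Hp&=0,\\
\partial_xu+\partial_yv+\partial_zw&=0,\\
\bu(t=0)&=\bu_0
\end{aligned}\right.
\end{align}
for $t>0$ and $z>0$. Here $\nabla_H=(\partial_x,\partial_y)$, and the pressure $p(t,x,y)$ is given by the outer flow. Throughout this work $p$ is smooth. One requires that $\bu$ and $w$ vanish at $z=0$ and that $\bu$ tends to the outer flow as $z\to\infty$. As in the primitive equations, $w$ has one horizontal derivative less than $\bu$, and no horizontal viscosity is available to control the term $w\partial_z\bu$.

In $2D$, Oleinik proved local existence for data which are monotone in $z$, see \cite{OS}. Proofs by energy methods are due to Alexandre, Wang, Xu and Yang \cite{AWXY} and to Masmoudi and Wong \cite{MW15}. Without monotonicity the problem is solvable for analytic data \cite{SC} and in the Gevrey class $2$ \cite{DG}. G\'erard-Varet and Dormy \cite{GD} showed that the linearization at a shear flow with a non-degenerate critical point is ill-posed in Sobolev spaces, by an instability found formally in \cite{CHT}. In \cite{GN,GuN} it is deduced that the nonlinear flow, if it exists, is not Lipschitz continuous. For recent work we refer to De Anna and Kortum \cite{DK} on the linearized equations in Gevrey spaces and to Zhu and Wang \cite{ZW} on degenerate critical points.

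In $3D$ the direction of $\bu$ usually changes with the height, which is called secondary flow. The solvability of the $3D$ system is the third open problem in the monograph of Oleinik and Samokhin \cite{OS}. Liu, Wang and Yang proved local existence for a class of flows without secondary flow \cite{LWY17}, and they showed that the linearization at a shear flow with secondary flow is ill-posed in Sobolev spaces \cite{LWY16}. Li, Masmoudi and Yang \cite{LMY} obtained well-posedness in the Gevrey class $2$ without any structural assumption.

Linear ill-posedness does not decide whether the nonlinear problem has a solution for given smooth data. We will show that in general it has none. The obstruction is local and does not involve the boundary conditions. We say that \eqref{eq:P} has a \emph{local solution at} $Z$ if there are $\bu\in C^3$ and $w\in C^1$ which satisfy \eqref{eq:P} near $(0,Z)$ in $\{t\geq0\}$. For an open ball $G$ with closure in $\{z>0\}$, let $\cD(G)$ be the Fr\'echet space of smooth $\R^2$-valued functions vanishing outside $G$. A property holds for \emph{generic} $\bg\in\cD(G)$ if it holds outside a countable union of nowhere dense sets. By Baire's theorem it then holds on a dense set.

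\begin{theorem}\label{th:1}
Let $\bu_*$ be smooth and let $G$ be any such ball. For generic $\bg\in\cD(G)$ the problem \eqref{eq:P} with $\bu_0=\bu_*+\bg$ has no local solution at any point of $G$.
\end{theorem}

The perturbation $\bg$ changes neither the compatibility conditions at the wall nor the data at infinity. It also preserves strict monotonicity of the components when it is small. A solution in $C^0([0,T],H^8_{\rm loc})$ is of class $C^3$ by the equation. Hence the problem of Oleinik and Samokhin has a negative answer in Sobolev spaces of high order, whatever loss of derivatives between data and solution is allowed.

Furthermore, we consider the steady equations, in which $x>0$ is the evolution variable,
\begin{align}\label{eq:S}
\left\{
\begin{aligned}
\bu\cdot\nabla_H\bu+w\partial_z\bu-\partial_{zz}\bu+\nabla_Hp&=0,\\
\partial_xu+\partial_yv+\partial_zw&=0,\\
\bu(x=0)&=\bu_0 .
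\end{aligned}\right.
\end{align}
Local solutions are defined as before, and $G$ is now a disc in the $(y,z)$-plane. We call $Z$ a \emph{turning point} of $\bu_0=(u_0,v_0)$ if at this point
\begin{align*}
u_0>0,\qquad \partial_z(v_0/u_0)=0,\qquad \partial_{zz}(v_0/u_0)\neq0 .
\end{align*}

\begin{theorem}\label{th:2}
Let $\bu_*$ be smooth. For generic $\bg\in\cD(G)$ the problem \eqref{eq:S} with $\bu_0=\bu_*+\bg$ has no local solution at any turning point of $\bu_0$ in $G$.
\end{theorem}

Having a turning point in $G$ is an open condition. If $u_*>0$ and $v_*/u_*$ is constant, then arbitrarily small $\bg$ create one. So data without a solution accumulate, in the $C^\infty$ topology, at every such profile, and in particular at the Blasius profile. Shen, Wang and Yang \cite{SWY} have recently given an existence and stability theorem near these profiles for solutions with bounded second derivatives. Theorem \ref{th:2} shows that such solutions cannot in general be of class $C^3$. We make no claim about solutions of lower regularity, or about steady data for which $\partial_z(v_0/u_0)$ has no zeros.

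The method also applies to the $2D$ equations
\begin{align}\label{eq:2D}
\partial_tv+v\partial_yv+w\partial_zv-\partial_{zz}v+\partial_yp=0,\quad \partial_yv+\partial_zw=0,\quad v(t=0)=v_0,
\end{align}
for which the elements of $\cD(G)$ are taken to be scalar.

\begin{theorem}\label{th:3}
Let $v_*$ be smooth. For generic $g\in\cD(G)$ the problem \eqref{eq:2D} with $v_0=v_*+g$ has no local solution with $v,w\in C^{10}$ at any point of $G$ where $\partial_zv_0=0$ and $\partial_{zz}v_0\neq0$.
\end{theorem}

Our removal of $w$ is modelled on Saal's work \cite{Saal} on the $3D$ primitive equations with half horizontal viscosity. Extending a cancellation of Masmoudi and Wong \cite{MW12}, he divides by a vertical derivative of the velocity, which is non-zero by a Rayleigh condition. This removes $w$ from the highest order estimate. In $3D$ some cross terms survive, and he absorbs them by a part of the horizontal viscosity.

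In our setting, division by $\partial_zu$, carried out by Crocco's change of variables, removes $w$ and leaves a single cross term. At a typical point of a secondary flow, $v$ satisfies a Rayleigh condition as a function of $u$. The vertical viscosity then acts like a horizontal viscosity of order $1/2$, an effect known as enhanced dissipation \cite{BCZ}. The cross term has the same order, and the viscosity dominates it on all vertical modes except one. On that mode, which is the one of \cite{GD}, the equation is backward parabolic. Since no mode is neutral, every $C^3$ solution is tangentially as regular as its data. The unstable mode then imposes a condition on the data, which generically fails.

Several tools have classical models. The freezing of coefficients on anisotropic boxes is in the spirit of Rothschild and Stein \cite{RS}, and the paralinearization is that of Bony \cite{Bony}. Proving non-solvability by solutions of the transposed equation and Baire's theorem goes back to H\"ormander \cite{Ho}; see M\'etivier \cite{Me} for nonlinear first order systems. A link between the instability of \cite{GD} and the harmonic oscillator was observed earlier by De Anna and Kortum, and a smoothing effect for monotone $2D$ flows was proved by Li, Wu and Xu \cite{LWX}.

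The paper has the following structure. Section 2 contains the notation, two lemmas and the reformulation of the equations without $w$. In Section 3 we prove an a priori estimate for a linearized equation, and in Section 4 we use it to obtain the regularity of solutions. In Section 5 we construct the perturbations of the data and prove Theorems \ref{th:1}--\ref{th:3}.

\section{Notations and basic Lemmas}
We work in variables $(t,x,y,s)$ with $t\geq0$, $x\in\R^d$ and $d\in\{0,1\}$. For $d=0$ all terms and factors involving $x$ are omitted. Subscripts $t,x,y,z,s$ denote derivatives. By $\norm{f}$ we mean the $L^2$-norm on $\{t>0\}$, and by $\norm{f}_0$ the $L^2$-norm on $\{t=0\}$. For a fixed $s_*\in\R$ we set
\begin{align*}
\Pi_\delta&=\{0\leq t<\delta,\ |x|<\delta,\ y\in\R,\ |s-s_*|<\delta\},\\
Q_\delta&=\Pi_\delta\cap\{|y|<\delta\},\qquad \Sigma_\delta=Q_\delta\cap\{t=0\}.
\end{align*}
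Functions in $C_c^\infty(Q_\delta)$ need not vanish at $t=0$.

Let $\varphi$ be smooth, even and supported in $\{\frac12\leq|\eta|\leq2\}$, with $\sum_{j\in\mathbb Z}\varphi(2^{-j}\eta)=1$ for $\eta\neq0$. Then $\varphi(\pm1)=1$. For $k=2,4,8,\dots$ let $\Delta_k$ be the Fourier multiplier in $y$ with symbol $\varphi(\eta/k)$, and let $\Delta_1=1-\sum_{k\geq2}\Delta_k$. We measure functions of frequency $k$ and source terms by
\begin{align*}
E_k(W)&=k^{1/4}\norm{W}+\norm{W_s},\\
E_k^*(F)&=\inf\left\{k^{-1/4}\norm{F_0}+\norm{F_1}\ :\ F=F_0+\partial_sF_1\right\}.
\end{align*}
For $\sigma>0$ the space $\cB^\sigma$ is defined by the norm
\begin{align*}
\norm{f}_{\cB^\sigma}=\norm{f}_{L^\infty}+\norm{f_y}_{L^\infty}+\sup_{k\geq1}k^\sigma\norm{\Delta_kf},
\end{align*}
and we write
\begin{align*}
R_k(f,g)=\Delta_k(fg)-f\Delta_kg-g\Delta_kf.
\end{align*}

\begin{lemma}\label{le:prod}
We have $\norm{R_k(f,g)}\leq Ck^{-\sigma-1}\norm{f}_{\cB^\sigma}\norm{g}_{\cB^\sigma}$. In particular, $\cB^\sigma$ is an algebra.
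\end{lemma}

\begin{proof}
Let both norms be $1$ and put $S_j=\sum_{i\leq j/8}\Delta_i$. Bony's decomposition reads
\begin{align*}
fg=\sum_jS_jf\,\Delta_jg+\sum_jS_jg\,\Delta_jf+\sum_{j/4\leq i\leq4j}\Delta_if\,\Delta_jg .
\end{align*}
As $\norm{\Delta_if}_{L^\infty}\leq C/i$, the operator $\Delta_k$ applied to the last sum has norm at most $C\sum_{j\geq k/C}j^{-1-\sigma}\leq Ck^{-1-\sigma}$. Moreover,
\begin{align*}
\Delta_k\sum_jS_jf\,\Delta_jg-f\Delta_kg=\sum_{k/C\leq j\leq Ck}\big([\Delta_k,S_jf]\Delta_jg+(S_jf-f)\Delta_k\Delta_jg\big).
\end{align*}
Since $f_y$ is bounded, the commutator has norm $O(1/k)$ on $L^2$ and $S_jf-f=O(1/k)$ in $L^\infty$. The second sum of the decomposition is treated in the same way.
\end{proof}

The next lemma concerns the operator $K=-\partial_{ss}+is^2$ on $L^2(\R)$, defined by its form on $\mathcal V=\{f\in H^1(\R): sf\in L^2\}$. Part a) is known \cite{Da,Bo}, and we include a short proof.

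\begin{lemma}\label{le:osc}\ \\
a) The operators $(K-\zeta)^{-1}$, $\partial_s(K-\zeta)^{-1}$ and $(K-\zeta)^{-1}\partial_s$ are bounded on $L^2(\R)$, uniformly for $1\leq|\Re\zeta|\leq2$.\\
b) Let $1\leq|\Re\nu|\leq2$ and $|\nu|\leq3$. If $f\in H^1((0,\infty)\times\R)$ has bounded support and $f_t+(K-\nu)f=F_0+\partial_sF_1$, then
\begin{align*}
\norm{f}_{L^2}+\norm{f_s}_{L^2}\leq C\left(\norm{f(t=0)}_{L^2}+\norm{F_0}_{L^2}+\norm{F_1}_{L^2}\right).
\end{align*}
\end{lemma}

\begin{proof}
a) The form of $e^{-i\pi/4}K$ is coercive on $\mathcal V$, and $\mathcal V$ embeds compactly in $L^2$. So $K$ has compact resolvent, and it is m-accretive. With the Hermite polynomials $H_j$, the functions
\begin{align*}
h_j=H_j(e^{i\pi/8}s)\exp(-e^{i\pi/4}s^2/2)
\end{align*}
satisfy $Kh_j=(2j+1)e^{i\pi/4}h_j$. An eigenfunction $f$ for any other eigenvalue satisfies $\int fh_j=0$ for all $j$. Then the Fourier transform of $fh_0$ is entire and vanishes to infinite order at $0$, so $f=0$. The real parts of the eigenvalues are thus $(2j+1)/\sqrt2$, and none lies in $\pm[1,2]$. It remains to bound the resolvent for large $|\beta|$, where $\beta=\operatorname{Im}\zeta$.

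Assume $\norm{f}_{L^2}=1$ and $\norm{(K-\zeta)f}_{L^2}\leq1$. Testing with $f$ gives $\norm{f'}_{L^2}^2\leq3$ and $\beta\geq-1$. In particular $|f|^2\leq2$. If $\beta\geq1$, we test with $\varrho f$, where
\begin{align*}
\varrho(s)=\max\big\{-1,\min\{1,16(|s|-\sqrt\beta)\}\big\}.
\end{align*}
The imaginary part yields
\begin{align*}
\int\varrho\,(s^2-\beta)|f|^2\leq1+16\sqrt3\leq30 .
\end{align*}
The integrand is non-negative. The set where $|\varrho|<1$ has measure $\frac14$ and carries at most half of the mass of $|f|^2$. Outside of it $\varrho\,(s^2-\beta)\geq\sqrt\beta/16$. Hence $\sqrt\beta\leq960$, and the first bound follows. The second one is obtained by testing with $f$, and the third one by duality, because $K^*$ is the complex conjugate of $K$.

b) Extend $f,F_0,F_1$ by zero to $t<0$ and take the Fourier transform in $t$. Then
\begin{align*}
(K-\nu+i\omega)\hat f=f(t=0)+\hat F_0+\partial_s\hat F_1\qquad\text{in }\mathcal V'.
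\end{align*}
The last two terms are handled by a) and Plancherel's theorem. For the first we use
\begin{align*}
(K-\nu+i\omega)^{-1}=\big(1+(\nu+1)(K-\nu+i\omega)^{-1}\big)(K+1+i\omega)^{-1}.
\end{align*}
Here $(K+1+i\omega)^{-1}f(t=0)$ is the Fourier transform of $e^{-t(K+1)}f(t=0)$, whose norm is at most $e^{-t}\norm{f(t=0)}_{L^2}$. This bounds $\norm{f}_{L^2}$. Testing the equation with $f$ then bounds $\norm{f_s}_{L^2}$.
\end{proof}

We now remove $w$ from the equations. Let $(\bu,w)$ be a local solution of \eqref{eq:P} with $u_z\neq0$. We use $s=u$ as the vertical coordinate and define $\tau\in C^2$ and $V\in C^3$ by
\begin{align*}
u_z=\tau(t,x,y,u),\qquad v=V(t,x,y,u).
\end{align*}
A variation $(\dot u,\dot v)$ of the velocity changes $\tau$ by $u_z\partial_z(\dot u/u_z)$ and $V$ by $\dot v-v_z\dot u/u_z$. So this is the nonlinear form of the division described in the introduction.

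For $L=\partial_t+\bu\cdot\nabla_H+w\partial_z-\partial_{zz}$ the equations give
\begin{align*}
Lu=-p_x,\qquad Lv=-p_y,\qquad Lu_z=u_zv_y-v_zu_y=\tau V_y,
\end{align*}
and by the chain rule
\begin{align*}
L[f(t,x,y,u)]=f_t+sf_x+Vf_y-p_xf_s-\tau^2f_{ss}.
\end{align*}
The same computation applies to \eqref{eq:S}, without $\partial_t$. In both cases we arrive at
\begin{align}\label{eq:C}
\begin{split}
\tau_t+s\tau_x+a^{-1}\left(V\tau_y-\tau V_y-p_1\tau_s-\tau^2\tau_{ss}\right)&=0,\\
V_t+sV_x+a^{-1}\left(VV_y-p_1V_s+p_2-\tau^2V_{ss}\right)&=0,
\end{split}
\end{align}
where $(p_1,p_2)=\nabla_Hp$. We will use \eqref{eq:C} in three situations:
\begin{itemize}
\item[(i)] for \eqref{eq:P}, with $d=1$ and $a=1$;
\item[(ii)] for \eqref{eq:S}, with $d=0$, $a=s$ and $x$ renamed to $t$;
\item[(iii)] for solutions of \eqref{eq:P} independent of $x$, with $d=0$ and $a=1$.
\end{itemize}
In case (ii) we always assume $s_*\geq4\delta$. The cross term in \eqref{eq:C} is $\tau V_y$. The leading coefficients of the linearization of \eqref{eq:C} are
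\begin{align}\label{eq:coef}
c=\frac Va,\qquad A=\frac{\tau^2}a,\qquad b_1=\frac\tau a,\qquad b_2=\frac{2\tau V_{ss}}a .
\end{align}
Where $\tau\neq0$ and the Rayleigh condition $c_{ss}\neq0$ holds, we have, because $a''=0$,
\begin{align}\label{eq:theta}
\theta:=\frac{b_1b_2}{2Ac_{ss}}=1+\frac{2a'c_s}{a\,c_{ss}} .
\end{align}

\section{A linearized equation}
Let $c,A,b_1,b_2$ be given real functions on $\Pi_{2\delta}$ such that for some $\Lambda\geq1$
\begin{align}\label{eq:A}
\norm{c}_{C^3}+\norm{(A,b_1,b_2)}_{C^1}\leq\Lambda,\qquad A,|c_{ss}|\geq\frac1\Lambda,\qquad\frac12\leq\frac{b_1b_2}{2Ac_{ss}}\leq2 .
\end{align}
Then $|b_1|$ and $|b_2|$ are also bounded from below. For $\C^2$-valued $W$ we consider
\begin{align*}
\cP_kW=(\partial_t+s\partial_x+c\partial_y)W-\partial_s(AW_s)-B_kW,\quad
B_k=\begin{pmatrix}0&k^{-1/2}b_1\partial_y\\k^{1/2}b_2&0\end{pmatrix}.
\end{align*}
We call $W\in H^1(\{t>0\})$ \emph{admissible} if it vanishes outside $\Pi_\delta$ and its Fourier transform in $y$ is supported in $\{k/2\leq|\eta|\leq2k\}$. The following estimate has no exponential loss in $k$, although the equation has a growing mode. The reason is that $W$ vanishes for large $t$.

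\begin{theorem}\label{th:lin}
There are $C$ and $k_0$, depending only on $\Lambda,\delta,s_*$, such that
\begin{align*}
E_k(W)\leq C\big(\norm{W}_0+E_k^*(\cP_kW)\big)
\end{align*}
for all $k\geq k_0$ and all admissible $W$.
\end{theorem}

For the proof we freeze the coefficients on small boxes which move with the flow. Let $r=k^{-1/5}$. For $P=(t_0,x_0,y_0,s_0)\in\Pi_{2\delta}$ we set
\begin{gather*}
T=\frac{t-t_0}{r^2},\qquad S=\frac{s-s_0}r,\\
X=\frac{x-x_0-s_0(t-t_0)}{r^3},\qquad Y=\frac{y-y_0-c(P)(t-t_0)}{r^3}.
\end{gather*}
We fix an even real function $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$. For a real Schwartz function $\psi_1$ we define
\begin{align*}
\psi_P=\psi(T)\psi(X)\psi(S)\psi_1(Y),\qquad\omega_P=(1+|Y|)^{-1}\mathbf 1_{\{|T|,|X|,|S|\leq1\}}.
\end{align*}
A \emph{frozen operator} $\cP_k^0$ at $P$ is obtained from $\cP_k$ by replacing $A,b_1,b_2$ with constants $A^0,b_1^0,b_2^0$, and $c$ with
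\begin{align*}
c^0=c(P)+c_1(s-s_0)+c_2(s-s_0)^2+c_3(t-t_0),\quad c_3=(c_t+sc_x+cc_y)(P).
\end{align*}
Here $A^0,b_1^0,b_2^0,c_1,c_2$ may differ from the values of $A,b_1,b_2,c_s,\frac12c_{ss}$ at $P$ by at most $r^2$. The corresponding matrix is denoted by $B_k^0$.

\begin{lemma}\label{le:freeze}
Let $W$ be admissible and $\cP_kW=F_0+\partial_sF_1$. Then $\cP^0_k(\psi_PW)=F_0^P+\partial_sF_1^P$, where $F_0^P,F_1^P$ vanish outside the support of $\psi_P$ and
\begin{align*}
k^{-1/4}|F_0^P|+|F_1^P|\leq C\omega_P\left(k^{-1/4}|F_0|+|F_1|+k^{-1/20}e_k(W)\right).
\end{align*}
The function $e_k(W)=k^{1/4}|W|+k^{-3/4}|W_y|+|W_s|$ satisfies $\norm{e_k(W)}\leq3E_k(W)$.
\end{lemma}

\begin{proof}
With $\mathcal X=\partial_t+s\partial_x+c\partial_y$ we can take
\begin{align*}
F_1^P={}&\psi_PF_1-A(\partial_s\psi_P)W+(A-A^0)\partial_s(\psi_PW),\\
F_0^P={}&\psi_PF_0-(\partial_s\psi_P)F_1+(\mathcal X\psi_P)W-A(\partial_s\psi_P)W_s-[B_k,\psi_P]W\\
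&+(c^0-c)\partial_y(\psi_PW)+(B_k-B_k^0)(\psi_PW).
\end{align*}
On the support of $\psi_P$ we have $|s-s_0|\leq r$ and $|t-t_0|+|x-x_0|+|y-y_0|\leq Cr^2(1+|Y|)$. The part of the linear Taylor polynomial of $c$ at $P$ that involves $t,x,y$ is $c_3(t-t_0)+r^3(c_x(P)X+c_y(P)Y)$. Therefore, on $\Pi_{2\delta}\cap\operatorname{supp}\psi_P$,
\begin{gather*}
|c-c^0|\leq Cr^3(1+|Y|)^3,\\
|c-c(P)|+|A-A^0|+|b_1-b_1^0|+|b_2-b_2^0|\leq Cr(1+|Y|).
\end{gather*}
Furthermore,
\begin{align*}
\mathcal X\psi_P=r^{-2}\partial_T\psi_P+r^{-3}(s-s_0)\partial_X\psi_P+r^{-3}(c-c(P))\partial_Y\psi_P=O(r^{-2}\omega_P).
\end{align*}
The powers of $|Y|$ are absorbed by the decay of $\psi_1$. Using $k^{-1/2}r^{-3}+rk^{1/2}\leq2r^{-2}$ and $rk^{-1/2}\leq r^3$ for the terms with $B_k$, we obtain
\begin{align*}
|F_1^P|&\leq C\omega_P\left(|F_1|+r^{-1}|W|+r|W_s|\right),\\
|F_0^P|&\leq C\omega_P\left(|F_0|+r^{-1}|F_1|+r^{-2}|W|+r^{-1}|W_s|+r^3|W_y|\right).
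\end{align*}
As $r^{-1}=k^{1/4-1/20}$ and $r^{-2}=r^3k=k^{1/2-1/10}$, this is the stated bound. The last assertion follows from $\norm{W_y}\leq2k\norm{W}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lin}]
We choose $\psi_1\neq0$ with Fourier transform supported in $[-1,1]$ and freeze with the exact values at $P$. Since $r^{-3}=k^{3/5}$, the function $H=\psi_PW$ has frequencies in $\{k/4\leq|\eta|\leq4k\}$ for large $k$.

\emph{The frozen operator.} We take the Fourier transform in $(x,y)$, with dual variables $(\xi,\eta)$. Both non-zero entries of the symbol of $B_k^0$ have modulus comparable to $k^{1/2}$. So this symbol is diagonalized by a matrix which is uniformly bounded together with its inverse. Its eigenvalues are $\pm(ib_1^0b_2^0\eta)^{1/2}$. Next,
\begin{align*}
s\xi+c^0\eta=c_2\eta(s-s_1)^2+\gamma(t)
\end{align*}
with a real number $s_1$ and a real affine function $\gamma$. We remove $\gamma$ by the factor $\exp(i\int_0^t\gamma)$ and substitute
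\begin{align*}
s-s_1=\ell s',\qquad t=\ell^2t'/A^0,\qquad\ell=(A^0/|c_2\eta|)^{1/4}.
\end{align*}
After a complex conjugation if $c_2\eta<0$, each of the two scalar operators becomes a multiple of
\begin{align*}
\partial_{t'}+K-\nu,\qquad\nu=\pm2\sqrt{\theta^0}\,e^{i\pi/4},\qquad\theta^0=\frac{b_1^0b_2^0}{4A^0c_2}\in\left[\tfrac12,2\right].
\end{align*}
Thus $|\Re\nu|=\sqrt{2\theta^0}\in[1,2]$ and $|\nu|\leq3$, and Lemma \ref{le:osc} b) applies. We scale back, use that $\ell$ is comparable to $k^{-1/4}$, and integrate in $(\xi,\eta)$. This gives
\begin{align}\label{eq:frozen}
E_k(H)\leq C\big(\norm{H}_0+E_k^*(\cP_k^0H)\big).
\end{align}

\emph{Integration over the centres.} Let $\cP_kW=F_0+\partial_sF_1$. By \eqref{eq:frozen}, Lemma \ref{le:freeze} and $|\partial_s\psi_P|\leq Cr^{-1}\omega_P$ we have
\begin{multline}\label{eq:box}
k^{1/4}\norm{\psi_PW}+\norm{\psi_PW_s}\\
\leq C\left(\norm{\omega_PW}_0+k^{-1/4}\norm{\omega_PF_0}+\norm{\omega_PF_1}+k^{-1/20}\norm{\omega_Pe_k(W)}\right).
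\end{multline}
Fix a point $(t,x,y,s)$ and regard $T,S,X,Y$ as functions of $P$. The first three are affine in $t_0$, $s_0$ and $x_0$, respectively, once the preceding ones are fixed. For $|T|\leq1$ the map $y_0\mapsto Y$ is a diffeomorphism of $\R$ with derivative $-r^{-3}(1+O(r^2))$. Hence
\begin{align*}
\int_{\Pi_{2\delta}}\omega_P^2\,dP\leq Cr^{6+3d}\quad\text{everywhere},\qquad\int_{\Pi_{2\delta}}\psi_P^2\,dP\geq\frac1Cr^{6+3d}\quad\text{on }\Pi_\delta .
\end{align*}
For the lower bound it suffices to use the centres with $t_0\geq t$. Squaring \eqref{eq:box} and integrating in $P$ yields
\begin{align*}
E_k(W)\leq C\left(\norm{W}_0+k^{-1/4}\norm{F_0}+\norm{F_1}+k^{-1/20}E_k(W)\right).
\end{align*}
For large $k$ the last term is absorbed.
\end{proof}

\section{Regularity under the Rayleigh condition}
In this section $(\tau,V)$ is a solution of \eqref{eq:C} on $Q_{2\delta}$ with
\begin{align}\label{eq:M}
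\norm{\tau}_{C^2}+\norm{V}_{C^3}\leq M,\qquad|\tau|,|c_{ss}|\geq\frac1M,\qquad\frac12\leq\theta\leq2 .
\end{align}
We choose a smooth function $\vartheta:\R\to(-2\delta,2\delta)$ with bounded derivatives and $\vartheta(y)=y$ for $|y|\leq\delta$. Replacing $y$ by $\vartheta(y)$ in the coefficients \eqref{eq:coef} leaves them unchanged on $Q_\delta$ and gives functions on $\Pi_{2\delta}$ which satisfy \eqref{eq:A}. Let $\cP_k$ be the corresponding operator. For $\chi\in C_c^\infty(Q_\delta)$ and $k\geq2$ the function
\begin{align*}
W_k^\chi=\big(\Delta_k(\chi\tau),\,k^{1/2}\Delta_k(\chi V)\big)
\end{align*}
is admissible. We show that the solution inherits the regularity in $y$ of its data, without loss.

\begin{theorem}\label{th:reg}
Let $N\geq2$ be an integer. Assume that $\norm{W_k^\chi}_0\leq D_\chi k^{-N}$ for all $k$ and all $\chi\in C_c^\infty(Q_\delta)$. Then
\begin{align*}
E_k(W_k^\chi)\leq Ck^{-N},\qquad E_k^*(\cP_kW_k^\chi)\leq Ck^{-N-1/4}.
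\end{align*}
The constant depends only on $M,N,\delta,s_*,p,\chi$ and finitely many of the numbers $D_{\chi'}$.
\end{theorem}

\begin{proof}
Consider the statement
\begin{align}\label{eq:H}
E_k(W_k^\chi)\leq C_\chi k^{1/4-\sigma}\qquad\text{for all $k$ and $\chi$}.
\end{align}
By \eqref{eq:M} it holds for $\sigma=\frac54$. We will show that \eqref{eq:H} with $\sigma\geq\frac54$ implies
\begin{align}\label{eq:para}
E_k^*(\cP_kW_k^\chi)\leq C'_\chi k^{-\sigma}.
\end{align}
For $\sigma\leq N$, Theorem \ref{th:lin} then gives \eqref{eq:H} with $\sigma+\frac14$ in place of $\sigma$; the values $k<k_0$ are covered by \eqref{eq:M}. After finitely many steps we reach $\sigma=N+\frac14$, which is the assertion.

Fix $\chi$ and a cutoff $\chi'\in C_c^\infty(Q_\delta)$ equal to $1$ near its support. Set $\tilde\tau=\chi'\tau$ and $\tilde V=\chi'V$. By \eqref{eq:H} and \eqref{eq:M},
\begin{align*}
\tilde\tau&\in\cB^\sigma,&\tilde\tau_s&\in\cB^{\sigma-1/4},&\tilde\tau_y&\in\cB^{\sigma-1},\\
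\tilde V&\in\cB^{\sigma+1/2},&\tilde V_s&\in\cB^{\sigma+1/4},&\tilde V_y&\in\cB^{\sigma-1/2}.
\end{align*}
Lemma \ref{le:prod} gives $\chi c\in\cB^{\sigma+1/2}$, $\chi A,\chi b_1\in\cB^\sigma$ and $(\chi A)_s\in\cB^{\sigma-1/4}$. We write $O(\cdot)$ for bounds in $\norm{\cdot}$ and $O_*(\cdot)$ for bounds in $E_k^*$. We multiply \eqref{eq:C} by $\chi$, apply $\Delta_k$, and treat the terms in turn.

a) For the terms with a derivative in $y$, Lemma \ref{le:prod} yields
\begin{align*}
\Delta_k(\chi c\,\tilde\tau_y)&=\chi c\,\partial_y\Delta_k\tilde\tau+O(k^{-\sigma}),\\
\Delta_k(\chi b_1\tilde V_y)&=\chi b_1\partial_y\Delta_k\tilde V+O(k^{-\sigma}),\\
\Delta_k(\chi c\,\tilde V_y)&=\chi c\,\partial_y\Delta_k\tilde V+O(k^{-\sigma-1/2}).
\end{align*}
The pressure terms are $O_*(k^{-\sigma})$ in the first equation and $O_*(k^{-\sigma-1/2})$ in the second. The same holds for the terms which arise when $\ch i$ is commuted with $\partial_t+s\partial_x$.

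b) For the viscous terms let $f\in\{\tilde\tau,\tilde V\}$. By the Leibniz rule and Lemma \ref{le:prod},
\begin{align*}
R_k(\chi A,f_{ss})=\partial_sR_k(\chi A,f_s)-R_k((\chi A)_s,f_s)=O_*(k^{-\sigma-3/4}).
\end{align*}
Since $\chi A=\chi a^{-1}\tilde\tau^2$, we also have $\Delta_k(\chi A)=2\chi a^{-1}\tau\Delta_k\tilde\tau+O(k^{-\sigma-1})$. We use the boundedness of $f_{ss}$ and the identity $A\partial_{ss}=\partial_sA\partial_s-A_s\partial_s$ to conclude that
\begin{align*}
\Delta_k(\chi A\tilde\tau_{ss})&=\chi\partial_s(A\partial_s\Delta_k\tilde\tau)+O_*(k^{-\sigma}),\\
\Delta_k(\chi A\tilde V_{ss})&=\chi\partial_s(A\partial_s\Delta_k\tilde V)+\chi b_2\Delta_k\tilde\tau+O_*(k^{-\sigma-1/2}).
\end{align*}

c) Put $\cM=\cP_k-\partial_t-s\partial_x$ and $\tilde W=W_k^{\chi'}$. After multiplying the second equation by $k^{1/2}$, a) and b) say that
\begin{align*}
(\partial_t+s\partial_x)W_k^\chi+\chi\cM\tilde W=O_*(k^{-\sigma}).
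\end{align*}
It remains to replace $\chi\cM\tilde W$ by $\cM W_k^\chi$. First,
\begin{align*}
E_k^*([\cM,\chi]\tilde W)\leq Ck^{-1/4}E_k(\tilde W)\leq Ck^{-\sigma}.
\end{align*}
Second, let $J=W_k^\chi-\chi\tilde W=[\Delta_k,\chi](\tilde\tau,k^{1/2}\tilde V)$. We apply Lemma \ref{le:prod} to $[\Delta_k,\chi]f=R_k(\chi,f)+f\Delta_k\chi$ and to its derivatives in $y$ and $s$. This gives
\begin{align*}
J=O(k^{-\sigma-1}),\qquad J_y=O(k^{-\sigma}),\qquad J_s=O(k^{-\sigma-3/4}).
\end{align*}
Hence $\cM J=O_*(k^{-\sigma})$, and \eqref{eq:para} is proved.
\end{proof}

\section{Non-existence of solutions}
We first describe the argument. Theorem \ref{th:reg} bounds every solution in terms of its data, even if solutions are not unique. If the data contain a wave packet of frequency $\kappa$, the solution at this frequency is therefore not larger than the packet. We test the equation with the solution of the transposed frozen equation that corresponds to the unstable mode. This shows that one component of the data is smaller by a factor $\kappa^{-1/20}$. A packet concentrated in that component leads to a contradiction.

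\subsection{The unstable mode}
Let $(\bar\tau,\bar V)$ be smooth data for \eqref{eq:C} near the closure of $\Sigma_{2\delta}$. We mark the coefficients \eqref{eq:coef} of these data, evaluated at $P_*=(0,0,0,s_*)$, by a bar, and we assume that
\begin{align}\label{eq:turn}
\bar\tau\neq0,\qquad\bar c_s=0,\qquad\bar c_{ss}\neq0\qquad\text{at }P_* .
\end{align}
By \eqref{eq:theta} this implies the identity
\begin{align}\label{eq:id}
\bar b_1\bar b_2=4\bar Ac_2,\qquad c_2:=\tfrac12\bar c_{ss}.
\end{align}

\begin{proposition}\label{pr:main}
Assume \eqref{eq:turn} and let $N\geq4$. There are real smooth functions $g_\kappa(x,y,s)$, $\kappa=2,4,8,\dots$, whose supports shrink to $P_*$ and with $\norm{g_\kappa}_{C^{N-1}}\to0$, such that the following holds. For every $M$ and all sufficiently large $\kappa$, the system \eqref{eq:C} has no solution on $Q_{2\delta}$ with $\norm{\tau}_{C^2}+\norm{V}_{C^3}\leq M$ and
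\begin{align}\label{eq:near}
\norm{(\tau,V)(t=0)-(\bar\tau,\bar V+g_\kappa)}_{C^{N+1}(\Sigma_{2\delta})}\leq\kappa^{-1}.
\end{align}
\end{proposition}

\begin{proof}
\emph{The perturbation.} Let $r=\kappa^{-1/5}$, $\eta=\kappa\operatorname{sgn}c_2$ and $\mu=e^{i\pi/4}(\kappa|c_2|/\bar A)^{1/2}$. We set
\begin{gather*}
\phi=\psi\Big(\frac x{r^3}\Big)\psi\Big(\frac y{r^3}\Big)\psi\Big(\frac{s-s_*}r\Big)e^{-i\eta y}e^{-\mu(s-s_*)^2/2},\qquad m=\norm{\phi}_0,\\
g_\kappa=2\kappa^{-N-1/2}m^{-1}\Re\phi .
\end{gather*}
The Gaussian has width $\kappa^{-1/4}\ll r$. So $m^2$ is comparable to $r^{3+3d}\kappa^{-1/4}\geq\kappa^{-29/20}$, and for every $j$
\begin{align}\label{eq:g}
\norm{g_\kappa}_{C^j}\leq C_j\kappa^{j-N+1/4},\qquad\norm{\partial_y^jg_\kappa}_0\leq C_j\kappa^{j-N-1/2}.
\end{align}
In particular $\norm{g_\kappa}_{C^{N-1}}\to0$ and $\norm{g_\kappa}_{C^2}\leq C/\kappa$.

\emph{Uniform bounds.} Suppose that solutions as in the statement exist for infinitely many $\kappa$. Below, $\kappa$ is large and constants do not depend on it. At $P_*$ the values of $\tau,c_s,c_{ss},A,b_1,b_2$ differ from the barred ones by $O(1/\kappa)$, and these functions are uniformly Lipschitz. So \eqref{eq:M} holds after decreasing $\delta$ and increasing $M$, independently of $\kappa$. From \eqref{eq:g} with $j=0$ and $j=N+1$ we get, for all $k$,
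\begin{align*}
\norm{\Delta_k(\chi g_\kappa)}_0\leq C\kappa^{-N-1/2}\min\{1,(\kappa/k)^{N+1}\}\leq Ck^{-N-1/2}.
\end{align*}
The rest of the data is bounded in $C^{N+1}$. Thus Theorem \ref{th:reg} applies uniformly in $\kappa$. Fix $\chi$ equal to $1$ near $P_*$ and put $W=W_\kappa^\chi$. Then
\begin{align}\label{eq:W}
E_\kappa(W)\leq C\kappa^{-N},\qquad E_\kappa^*(\cP_\kappa W)\leq C\kappa^{-N-1/4}.
\end{align}

\emph{The test function.} Let $\cP^0_\kappa$ be the frozen operator at $P_*$ with the constants $\bar A,\bar b_1,\bar b_2$, $c_1=0$ and $c_2$ from \eqref{eq:id}. This choice is allowed because $C/\kappa\leq r^2$. We define
\begin{align*}
\Phi=\exp\Big(-i\eta\big(y-c(P_*)t-\tfrac12c_3t^2\big)-\bar A\mu t-\tfrac12\mu(s-s_*)^2\Big)\,\mathbf z,\quad
\mathbf z=\Big(\frac{\kappa^{1/2}\bar b_2}{2\bar A\mu},\,1\Big).
\end{align*}
The vector $\mathbf z$ does not depend on $\kappa$. Since $\bar A\mu^2=i\eta c_2$, we have
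\begin{align*}
-(\partial_t+s\partial_x+c^0\partial_y)\Phi-\bar A\Phi_{ss}=2\bar A\mu\,\Phi .
\end{align*}
By \eqref{eq:id}, $(2\bar A\mu)^2=i\eta\bar b_1\bar b_2$. Hence the transpose of $B_\kappa^0$ maps $\Phi$ to
\begin{align*}
\big(\kappa^{1/2}\bar b_2\Phi_2,\,-\kappa^{-1/2}\bar b_1\partial_y\Phi_1\big)=2\bar A\mu\,\Phi .
\end{align*}
So $\Phi$ is annihilated by the transpose of $\cP_\kappa^0$, taken with respect to the bilinear pairing.

We apply Lemma \ref{le:freeze} at $P=P_*$ with $\psi_1=\psi$. Then $\psi_P\Phi=\phi\,\mathbf z$ at $t=0$, and integration by parts gives
\begin{align*}
I:=\int_{t=0}\phi\,W\cdot\mathbf z=-\int_{t>0}\big(F_0^P\cdot\Phi-F_1^P\cdot\Phi_s\big).
\end{align*}
As $\Re\mu$ is a positive multiple of $\kappa^{1/2}$, the $L^2$-norm of $\kappa^{1/4}|\Phi|+|\Phi_s|$ over the support of $\psi_P$ in $\{t>0\}$ is at most $Cm$. Together with Lemma \ref{le:freeze} and \eqref{eq:W} this yields
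\begin{align}\label{eq:upper}
|I|\leq C\kappa^{-N-1/20}m .
\end{align}

On the other hand, $\chi g_\kappa=g_\kappa$, and by \eqref{eq:near}
\begin{align*}
\norm{W-(0,\kappa^{1/2}\Delta_\kappa g_\kappa)}_0\leq C\kappa^{-N-1/2}.
\end{align*}
The Fourier transform of $\phi$ in $y$ is concentrated at $-\eta$, on the scale $r^{-3}=o(\kappa)$. Since $\varphi(\pm1)=1$, it follows that $\norm{\Delta_\kappa\phi-\phi}_0=o(m)$. For the same reason $\int_{t=0}\phi^2=o(m^2)$. Therefore
\begin{align*}
I=\kappa^{-N}m^{-1}\int_{t=0}(|\phi|^2+\phi^2)+o(\kappa^{-N}m)=(1+o(1))\,\kappa^{-N}m,
\end{align*}
which contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
Let $G'$ be a ball with rational centre and radius whose closure lies in $G$, and let $M\in\N$. We denote by $\cF(G',M)$ the set of all $\bg\in\cD(G)$ for which \eqref{eq:P} with $\bu_0=\bu_*+\bg$ has a solution on $[0,1/M]\times G'$ with $\norm{\bu}_{C^3}\leq M$. If there is a local solution at some point of $G$, then $\bg$ lies in one of these countably many sets. So it suffices to show that each of them is nowhere dense.

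Suppose that $\cF=\cF(G',M)$ is dense in a non-empty open set $\mathcal O$. The derivatives of order at most two at the centre $Z$ of $G'$ can be varied freely. Hence there is $\bar\bg\in\mathcal O$ such that, for $\bar\bu=\bu_*+\bar\bg$, the vectors $\bar\bu_z$ and $\bar\bu_{zz}$ are linearly independent at $Z$. After a horizontal translation and rotation, $Z$ lies on the $z$-axis and
\begin{align*}
\bar u_z>0,\qquad\bar v_z=0,\qquad\bar v_{zz}\neq0\qquad\text{at }Z .
\end{align*}
Put $s_*=\bar u(Z)$. The transformed data $(\bar\tau,\bar V)$ satisfy \eqref{eq:turn} in case (i), because $\bar V_s=0$ and $\bar V_{ss}=\bar v_{zz}/\bar u_z^2$ at $P_*$.

If $\bg\in\cF$ is close to $\bar\bg$ in $C^2$, the bound $\norm{\bu}_{C^3}\leq M$ keeps $u_z$ above a positive constant on a fixed neighbourhood of $(0,Z)$. By the inverse function theorem there are $\delta$ and $M'$, independent of $\bg$, such that $(\tau,V)$ is defined on $Q_{2\delta}$ and $\norm{\tau}_{C^2}+\norm{V}_{C^3}\leq M'$.

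Choose $N\geq4$ such that $\mathcal O$ contains a $C^{N-1}$-ball in $\cD(G)$ around $\bar\bg$, and take $g_\kappa$ from Proposition \ref{pr:main}. Let $\bg_\kappa$ be equal to $(0,g_\kappa(x,y,\bar u))$ near $Z$ and zero elsewhere. For large $\kappa$ we have $\bar\bg+\bg_\kappa\in\mathcal O$, and the transform of $\bar\bu+\bg_\kappa$ is $(\bar\tau,\bar V+g_\kappa)$. The transform of the data is continuous in the $C^\infty$ topology, and $\cF$ is dense in $\mathcal O$. So for each large $\kappa$ some element of $\cF$ close to $\bar\bg+\bg_\kappa$ satisfies \eqref{eq:near}. This contradicts Proposition \ref{pr:main}. \qed

\subsection{Proof of Theorem \ref{th:2}}
We define $\cF(G',M)$ as before, for \eqref{eq:S}, and require in addition that $\bu_0$ has a turning point in $G'$. Suppose that this set is dense in a non-empty open set $\mathcal O$. Then there is $\bar\bg\in\mathcal O$ such that $\bar\bu=\bu_*+\bar\bg$ has a turning point $Z=(y_*,z_*)\in G'$, and we may take $y_*=0$.

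Multiplying $\bar\bu$ by $1+\varepsilon(z-z_*)\chi$, with a cutoff $\chi$ equal to $1$ near $Z$, does not change $\bar v/\bar u$. So we may also assume $\bar u_z(Z)\neq0$. We are now in case (ii) with $s_*=\bar u(Z)>0$, and $c=V/s$ is the ratio $v/u$. At $P_*$ we have
\begin{align*}
\bar c_s=\frac{\partial_z(\bar v/\bar u)}{\bar u_z}=0,\qquad\bar c_{ss}=\frac{\partial_{zz}(\bar v/\bar u)}{\bar u_z^2}\neq0 .
\end{align*}
Thus \eqref{eq:turn} holds. The last two paragraphs of the proof of Theorem \ref{th:1} apply with $|u_z|$ in place of $u_z$ and give a contradiction. \qed

\subsection{Proof of Theorem \ref{th:3}}
Now let $\cF(G',M)$ be the set of all $g$ for which $v_0=v_*+g$ has a point in $G'$ with $\partial_zv_0=0\neq\partial_{zz}v_0$, and \eqref{eq:2D} has a solution on $[0,1/M]\times G'$ with $\norm{(v,w)}_{C^{10}}\leq M$. Suppose that this set is dense in a non-empty open set $\mathcal O$. Take $\bar g\in\mathcal O\cap\cF(G',M)$, and let $Z=(0,z_*)$, after a translation, be such a point of $\bar v=v_*+\bar g$.

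We complete each of these solutions to a $3D$ solution. Fix $\chi\in C_c^\infty(G')$ equal to $1$ near $Z$ and solve
\begin{align*}
h_t+\chi vh_y+\chi wh_z-h_{zz}=-\chi w\quad\text{on }[0,1/M]\times\R^2,\qquad h(t=0)=0 .
\end{align*}
The $H^{10}$ energy estimate for this linear equation is uniform when $\varepsilon\partial_{yy}$ is added to the viscosity. It yields a solution bounded in $L^\infty_tH^{10}(\R^2)$. By the equation, $\partial_t^jh$ is bounded in $L^\infty_tH^{10-2j}(\R^2)$ for $j\leq4$. Hence $\norm{h}_{C^3}$ is bounded in terms of $M$ and $\chi$.

With $u=z+h$, the triple $(u,v,w)$ solves \eqref{eq:P} near $(0,Z)$ and does not depend on $x$. We are in case (iii) with $s_*=z_*$. The data are $\tau=1$ and $V=v_0$, so \eqref{eq:turn} holds for $(1,\bar v)$. As before, $(\tau,V)$ is defined and uniformly bounded in $C^2\times C^3$ on a fixed box $Q_{2\delta}$. For a suitable $N$ and large $\kappa$ we have $\bar g+g_\kappa\in\mathcal O$. Elements of $\cF(G',M)$ close to $\bar g+g_\kappa$ then satisfy \eqref{eq:near}, in contradiction to Proposition \ref{pr:main}. \qed

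\end{document}
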